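# Explicit linear codes achieve list-recovery capacity over constant-size fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit codes that are linear over an alphabet of constant size and can be list recovered, and hence list decoded, up to capacity in deterministic polynomial time. Their list sizes approach the generalized Singleton bound for decoding and match the best known bound for random linear codes for recovery. They are ordinary one-point algebraic-geometry codes, with no folding, concatenation or passage to a subcode.

## 1. Introduction

Let $C\subseteq K^n$ be a code of rate $R$, and let $S_1,\dots,S_n\subseteq K$ be sets of size at most $\ell$. *List recovery from agreement $\alpha$* asks for all $c\in C$ with $c_a\in S_a$ for at least $\alpha n$ positions $a$. List decoding is the case $\ell=1$. A family of codes *achieves capacity* if the list is small at $\alpha=R+\varepsilon$.

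**Problem.** Are there explicit codes, *linear over their alphabet* and with alphabet size independent of $n$, that can be list recovered, or even list decoded, up to capacity in polynomial time?

Linearity over the alphabet is needed, for example, to take tensor products [FRW].

### Previous results

Each of the following lines of work gives up one requirement.

* **Random linear constructions.** Random linear codes [AGL] and randomly punctured algebraic-geometry (AG) codes [BDGZ] achieve list-decoding capacity over constant-size fields; see also [YZ]. For list recovery, random linear codes have list size $(\ell/(R+\varepsilon))^{O(R/\varepsilon+1)}$ [BCDZ], and every linear code needs $\ell^{\Omega(R/\varepsilon)}$ [LS]. These results give neither explicit codes nor decoders.
* **Explicit codes linear only over a subfield.** These include folded Reed–Solomon codes [GR, CZ] and, over constant alphabets, subcodes of AG codes [GRZ] and expander-based codes [JMST, GGH].
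* **Reed–Solomon codes, which need $|K|\ge n$.** In large characteristic, all of them can be decoded up to capacity with polynomial list size [BCPZZ, Jer]. This fails in small characteristic [AGG2]. Alrabiah, Goyal and Guruswami [AGG1] construct Reed–Solomon codes over fields of size $n^{O_\varepsilon(1)}$ that achieve list-decoding capacity with list size $O((1-R)/\varepsilon)$, and they give deterministic decoders.

To our knowledge, no explicit linear codes over constant-size fields were known to achieve capacity at all rates, even without a decoder. Nor was there a randomized construction with an efficient decoder. For ordinary AG codes over such fields, efficient decoding required the Guruswami–Sudan agreement of about $\sqrt R$ [GuS].

### Our result

**Theorem 1.** Fix $\varepsilon\in(0,1)$ and integers $L,\ell\ge1$. There are a field $K$ of characteristic 2 and size $2^{2^{\mathrm{poly}(L,\ell,1/\varepsilon)}}$, and an infinite geometric progression of lengths $n$, with the following property. For each such $n$ and each $1\le k\le(1-\varepsilon)n$, a deterministic $\mathrm{poly}(n)$-time algorithm outputs a generator matrix of a $K$-linear one-point AG code $C\subseteq K^n$ of rate $R=k/n$ such that:

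**(a)** For every $y\in K^n$, any $L+1$ distinct codewords have average distance more than $\frac{L}{L+1}(1-R-\varepsilon)n$ from $y$.

**(b)** For all $S_1,\dots,S_n\subseteq K$ of size at most $\ell$, the list at agreement $R+\varepsilon$ has size at most
$$\left(\frac{3\ell}{R+\varepsilon}\right)^{2(R+\varepsilon)/\varepsilon}.$$

**(c)** A deterministic $\mathrm{poly}(n)$-time algorithm outputs this list.

Part (a) is within $\varepsilon$ of the generalized Singleton bound $\frac L{L+1}(1-R)$ [ST]. In particular, it gives list size $\lceil1/\varepsilon\rceil$ at radius $1-R-2\varepsilon$.

Our field size is doubly exponential in the parameters, whereas random constructions achieve a single exponential. The exponent of the running time may also depend on the parameters.

### Method

We start from the key idea of Brakensiek, Dhar, Gopi and Zhang [BDGZ], which builds on [GZ, AGL]. A gap to capacity lets one delete a small fraction of the coordinates. A failure therefore forces many "faulty" coordinates, where a rank drops, and Bézout's theorem says that few points of the curve are faulty. They finish the argument by choosing the points independently at random.

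We replace randomness by Galois conjugation. Each generator of the Galois group moves only one small block of evaluation points, and the gap lets us delete that block. This makes the obstruction Galois invariant. Every fault then repeats at all conjugate points, which violates Bézout's bound.

The decoder uses the same deletion and repetition. It also needs a new tool, Lemma 5, which finds the agreement sets before any codeword is known.

Evaluation points of distinct prime degrees were used for repair by Tamo, Ye and Barg [TYB]. We know [AGG1] only through the accounts in [CGGGRZ, AGG2]. It also uses points in an extension field, so its method may overlap with the genus-zero case of ours. We claim nothing new for Reed–Solomon codes.

## 2. The codes

Fix integers $s\ge2$ and $D\ge3$, to be chosen in Section 7. Let $p_1,\dots,p_s$ be the first $s$ primes that are at least $D$. Put
$$N=p_1\cdots p_s,\qquad q_0=4^{\varphi(N)},\qquad q=q_0^2,\qquad K=\mathbb F_{q^N},$$
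where $\varphi$ is Euler's function. Then $N\mid q-1$ and $q_0\ge(N+1)^2\ge4N$.

**Lemma 2.** Let $i\ge1$ and $m=2Nq_0^i$. There is an explicit smooth projective geometrically irreducible curve $X/\mathbb F_q$ of genus $g\le m$ with a rational point $\infty$. For each $j$, it has $m$ pairwise non-conjugate points of degree $p_j$ over $\mathbb F_q$.

*Proof.* Let $T$ be the $i$-th curve of the Garcia–Stichtenoth tower
$$x_{u+1}^{q_0}+x_{u+1}=x_u^{q_0}/(x_u^{q_0-1}+1)\qquad(1\le u<i).$$
By [GaS], its genus is at most $q_0^i$, and $x_1$ has a single pole, which is rational and has order $q_0^{i-1}$. Moreover, $x_1$ takes each value $\beta\in\mathbb F_q\setminus\mathbb F_{q_0}$ at $q_0^{i-1}$ rational points.

Let $X$ be the cover of $T$ given by $y^N=x_1$. Since $N$ is odd, the pole is totally ramified. Hence $X$ is geometrically irreducible and has a rational point $\infty$. The cover is tame and ramifies only above the zeros and the pole of $x_1$. So
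$$2g-2\le N(2q_0^i-2)+N(q_0^{i-1}+1),$$
which gives $g\le m$.

At least $(p_j-1)(q-1)/N-q_0$ elements $\beta\in\mathbb F_q\setminus\mathbb F_{q_0}$ have $\zeta=\beta^{(q-1)/N}$ of order $p_j$. If $y^N=\beta$, then $y^q=\zeta y$, so $y$ has degree $p_j$. Each such $\beta$ thus gives $q_0^{i-1}N/p_j$ conjugacy classes of points of degree $p_j$. The total is at least
$$q_0^{i-1}\left(\tfrac23(q_0^2-1)-\tfrac13Nq_0\right)\ge m.\qquad\square$$

Call the $m$ chosen points of degree $p_j$ *block $j$*. Let $P_1,\dots,P_n\in X(K)$, with $n=sm$, be the points of all the blocks.

Let $E=K(X)$. Let $\mathcal L(h)\subseteq E$ be the space of functions that are regular away from $\infty$ and have pole order at most $h$ there. We use two standard facts:

* $\dim_K\mathcal L(h)\ge h+1-g$.
* A nonzero element of $\mathcal L(h)$ has at most $h$ zeros, counted with multiplicity.

Let $e$ be least with $\dim\mathcal L(e)=k$, so that $e\le k-1+g$. The code is
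$$C=\{(f(P_1),\dots,f(P_n)):f\in\mathcal L(e)\}.$$
Our parameters will satisfy $e+g<n$, so we identify codewords with functions.

The group $\mathrm{Gal}(K/\mathbb F_q)$ is generated by elements $\sigma_1,\dots,\sigma_s$, where $\sigma_j$ has order $p_j$. It acts on $X(K)$ and on $E$, preserves each $\mathcal L(h)$, and satisfies $(\sigma f)(\sigma P)=\sigma(f(P))$. The property we use throughout is this:

> $\sigma_j$ fixes every evaluation point outside block $j$. The points of block $j$ have pairwise disjoint $\sigma_j$-orbits, each of size $p_j\ge D$.

**Computation.** The field $E$ is built from $K(x_1)$ by $O(\log n)$ explicit separable extensions of constant degree, so it has a description of size $\mathrm{poly}(n)$. We use two known deterministic polynomial-time routines for finite separable extensions of $K(x)$, with $K$ fixed.

1. Field arithmetic, valuations and values at points, and bases of Riemann–Roch spaces [He]; see also [SAKSD] for this tower. These give the generator matrix of $C$.
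2. For fixed $w$, the irreducible components of the zero set in $\mathbb P^w_E$ of forms of bounded degree, described by equations and generic points [Ch].

## 3. A subspace-design inequality

For an $\mathbb F_2$-subspace $W\subseteq\mathcal L(e)$, write $W_a=\{f\in W:f(P_a)=0\}$.

**Theorem 3.** Suppose $2^{d^2}\le D$, and put $\kappa=e+(d-1)(m+g)$. Every $\mathbb F_2$-subspace $W\subseteq\mathcal L(e)$ of dimension at most $d$ satisfies
$$\sum_{a=1}^n\dim W_a\le\kappa\dim W.$$

*Proof.* Let $W$ be a counterexample of least dimension $b$. A basis $f=(f_1,\dots,f_b)^{\mathsf T}$ identifies $W$ with $\mathbb F_2^b$. Let $A_a$ be the reduced echelon matrix over $\mathbb F_2$ whose rows are a basis of $W_a$. Then $A_af(P_a)=0$. There are at most $2^{b^2}\le D$ distinct matrices $A_a$.

**Step 1: every nonzero $E$-subspace $V\subseteq E^b$ satisfies**
$$\sum_a\dim_E A_aV>\kappa\dim_EV.\tag{1}$$

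Let $\Omega$ be an algebraic closure of $E$. For subspaces $U\subseteq\Omega^b$, put
$$\Phi(U)=\sum_a\dim(U\cap\Omega W_a)-\kappa\dim U.$$
Since $\Phi(U+U')+\Phi(U\cap U')\ge\Phi(U)+\Phi(U')$, the maximizers of $\Phi$ are closed under intersection. The smallest maximizer is therefore invariant under every automorphism of $\Omega$. So its reduced echelon basis has entries in the fixed field of $\mathrm{Aut}(\Omega)$, which is $\mathbb F_2$.

By the minimality of $W$, proper subspaces defined over $\mathbb F_2$ have $\Phi\le0<\Phi(\Omega^b)$. The smallest maximizer is thus $\Omega^b$, and $\Phi(U)<\Phi(\Omega^b)$ for every proper $U$. Taking $U=(\Omega V)^\perp$ gives (1).

**Step 2: deleting a block gives a Galois-invariant subspace.** For $i\ge0$, let
$$M_i=\{h\in\mathcal L(e+i(m+g))^b:\ A_ah(P_a)=0\text{ for all }a\},$$
and let $V_i$ be the $E$-span of $M_i$. The spaces $V_i$ increase, and $0\ne f\in V_0$. Hence $V_i=V_{i+1}$ for some $i\le b-1$. Put $V=V_i$ and $r=\dim V$.

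Let $h\in M_i$. Since $A_a$ has entries in $\mathbb F_2$, the vector $\sigma_jh$ satisfies all the constraints outside block $j$. Choose a nonzero $\psi\in\mathcal L(m+g)$ that vanishes on block $j$. Then $\psi\,\sigma_jh\in M_{i+1}$, so $\sigma_jh\in V$. This holds for every $j$, so $V$ is invariant under $\mathrm{Gal}(K/\mathbb F_q)$.

**Step 3: counting faults.** Let $M$ be a $b\times r$ matrix whose columns lie in $M_i\subseteq\mathcal L(\kappa)^b$ and form a basis of $V$.

For $P\in X(K)\setminus\{\infty\}$, let $\mathcal O_P$ be the local ring. The module $V\cap\mathcal O_P^b$ is free of rank $r$; let $U_P$ be a basis matrix for it. Write $M=U_PC_P$, where $C_P$ is an $r\times r$ matrix over $\mathcal O_P$, and put $\nu(P)=\operatorname{ord}_P\det C_P$. For each matrix $A$ among the $A_a$, define the *fault*
$$\delta_A(P)=\dim_EAV-\operatorname{rank}\big(AU_P(P)\big)\ge0.$$
Since $V$ is Galois invariant, $\delta_A$ is constant on Galois orbits.

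For a square matrix over $\mathcal O_P$, the order of its determinant is at least its corank at $P$. As $A_aU_{P_a}C_{P_a}$ vanishes at $P_a$, this gives
$$\dim_EA_aV-\delta_{A_a}(P_a)\le\operatorname{corank}C_{P_a}(P_a)\le\nu(P_a).\tag{2}$$

Now fix $A$. Choose $\dim AV$ of its rows that are independent on $V$. Complete them with coordinate rows to an $r\times b$ matrix $A'$ that is injective on $V$. Then $\det(A'M)$ is a nonzero element of $\mathcal L(r\kappa)$. Its order at $P$ is at least $\delta_A(P)+\nu(P)$, because $A'U_P(P)$ has corank at least $\delta_A(P)$. Writing $\nu=\sum_P\nu(P)$, we get
$$\sum_P\delta_A(P)\le r\kappa-\nu.$$

The points $P_a$ have disjoint orbits of size at least $D$, so $\sum_a\delta_A(P_a)\le(r\kappa-\nu)/D$. There are at most $D$ matrices $A$. Summing (2) over $a$ therefore gives
$$\sum_a\dim_EA_aV\le\nu+(r\kappa-\nu)=r\kappa,$$
contradicting (1). $\square$

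## 4. List sizes

Assume in this section that
$$d\ge L,\qquad d>2\ell/\varepsilon,\qquad 2^{d^2}\le D,\qquad\kappa<(R+\varepsilon/2)n.\tag{3}$$
That a design inequality bounds list sizes is due to Chen and Zhang [CZ] for decoding and to Brakensiek, Chen, Dhar and Zhang [BCDZ] for recovery. We include short proofs.

**Proof of (a).** For a nonempty set $J$ of at most $L+1$ codewords, put
$$\mathrm{wt}(J)=\sum_a\max\big(0,\ |\{f\in J:f(P_a)=y_a\}|-1\big).$$
We show by induction that $\mathrm{wt}(J)\le\kappa(|J|-1)$. This is clear if $|J|=1$.

Otherwise, let $f_0,\dots,f_r\in J$ be an $\mathbb F_2$-affine basis of the affine span of $J$, and let $W$ be its direction space. Let $J_i$ consist of the elements of $J$ that lie in the affine span of $f_0,\dots,f_i$ but not in that of $f_0,\dots,f_{i-1}$.

Elements of distinct parts $J_i$ are affinely independent. So if the codewords that agree with $y$ at $a$ meet $b_a$ parts, then $\dim W_a\ge b_a-1$. By Theorem 3 and induction,
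$$\mathrm{wt}(J)=\sum_a\max(0,b_a-1)+\sum_{i=0}^r\mathrm{wt}(J_i)\le\kappa r+\kappa(|J|-r-1).$$

Thus $L+1$ codewords have at most $n+L\kappa$ agreements with $y$ in total. Their total distance from $y$ is at least $L(n-\kappa)>L(1-R-\varepsilon)n$. $\square$

**Proof of (b).** Put $\alpha=R+\varepsilon$. Suppose the list contains $d$ codewords that are independent over $\mathbb F_2$, and let $U$ be their span. If $n_a$ of them take a value in $S_a$ at $P_a$, then $\dim U_a\ge n_a-\ell$. Theorem 3 gives $\alpha nd-\ell n\le\kappa d$, contradicting (3). So the list spans an $\mathbb F_2$-space $W$ of dimension less than $d$.

We claim that every random variable $F$ on $W$ satisfies the entropy inequality
$$(n-\kappa)H(F)\le\sum_aH(F(P_a)).\tag{4}$$
This is a discrete Brascamp–Lieb inequality, and we prove it by the standard doubling argument. Let $\Delta(F)$ be the left side minus the right side. Among the maximizers of $\Delta$, take $F$ of largest entropy, and let $F'$ be an independent copy.

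For every additive map $\pi$,
$$2H(\pi F)\ge H(\pi(F+F'))+H(\pi F\mid F+F'),$$
with equality when $\pi$ is the identity. Hence
$$2\Delta(F)\le\Delta(F+F')+\mathbb E\,\Delta(F\mid F+F').$$
So $F+F'$ is also a maximizer, and $H(F+F')\le H(F)=H(F+F'\mid F')$.

It follows that $F+F'$ is independent of $F'$. The law of $F$ is then invariant under translation by differences of elements of its support. So $F$ is uniform on a coset of a subspace $U$, and $\Delta(F)=\sum_a\dim U_a-\kappa\dim U\le0$ by Theorem 3. This proves (4).

Now let $F$ be uniform on the list, whose size is $M\ge1$. Let $\beta_a=\Pr[F(P_a)\in S_a]$, and let $\beta\ge\alpha$ be the mean of the $\beta_a$. With $h_2$ the binary entropy function,
$$H(F(P_a))\le h_2(\beta_a)+\beta_a\log\ell+(1-\beta_a)\log M.$$
By (4), concavity, and $h_2(\beta)\le\beta\log(3/\beta)$,
$$\log M\le\frac{\beta}{\beta-\kappa/n}\log\frac{3\ell}\beta\le\frac{2\alpha}{\varepsilon}\log\frac{3\ell}{\alpha}.\qquad\square$$

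## 5. Finding the zero set of an unknown equation

For a reduced closed set $Y\subseteq\mathbb P^w_E$, let $\mathrm{HF}_Y(t)$ be the $E$-dimension of the space of degree-$t$ forms modulo those that vanish on $Y$. The following bound is a form of a theorem of Chardin and Philippon [CP]. We give a proof that works over our imperfect field $E$.

**Lemma 4.** Let $Y$ be a union of $r$-dimensional irreducible components of the zero set in $\mathbb P^w_E$ of some forms of degree $\delta$. Then
$$\mathrm{HF}_Y(2w\delta)\ge\deg Y\cdot(w\delta)^r/r!.$$

*Proof.* The case $r=w$ is clear, so let $c=w-r\ge1$. Since $E$ is infinite, we can choose coordinates such that $u_0,\dots,u_r$ have no common zero on $Y$. Set $u_0=1$, $E'=E(u_1,\dots,u_r)$ and $v=(u_{r+1},\dots,u_w)$.

The generic fibre of $Y\to\mathbb P^r$ is a finite subscheme of $\mathbb A^c_{E'}$ of degree $\deg Y$. It suffices to show that monomials in $v$ of degree at most $c\delta$ span its coordinate ring. Indeed, we can then take a basis of such monomials and multiply it by all monomials in $u_1,\dots,u_r$ of degree at most $w\delta$. The products are independent over $E$.

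The points of this fibre are isolated zeros of the given forms. They are therefore isolated zeros of $c$ general linear combinations $Q_1,\dots,Q_c$ of those forms. Let $A$ be the product of the local rings of $E'[v]/(Q_1,\dots,Q_c)$ at these points. We show that polynomials of degree at most $c\delta$ span $A$. For this we may extend $E'$ to its algebraic closure.

Write $Q_i(v)-Q_i(v')=\sum_jg_{ij}(v,v')(v_j-v_j')$ with $\deg g_{ij}<\delta$, and let $G=\det(g_{ij})$. By Cramer's rule, $(v_j-v_j')G=0$ in $A\otimes A$. Hence
$$\mathfrak a=\{(1\otimes\mu)G:\ \mu\text{ a linear functional on }A\}$$
is an ideal of $A$. Its elements are represented by polynomials of degree at most $c\delta$.

Wiebe's lemma [BH, §2.3] states that if $Q_i=\sum_jg_{ij}\cdot(v_j-p_j)$, for $1\le i\le c$, have an isolated common zero at $p$, then $\det(g_{ij})$ is nonzero in $\mathcal O_p/(Q_1,\dots,Q_c)$. So $G(p,\cdot)\neq0$ in $A$ for every point $p$ of $A$. Thus $\mathfrak a$ lies in no maximal ideal, and $\mathfrak a=A$. $\square$

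**Lemma 5 (partition lemma).** For each $w\ge1$ there is an integer $C_w\le2^{\mathrm{poly}(w)}$ with the following property. Fix an integer $\lambda\ge2$ and put $\Lambda=\lambda^{w(w+1)}$. Suppose we are given a set $Z\subseteq X(K)\setminus\{\infty\}$ and a vector $u(z)\in K^{w+1}$ for each $z\in Z$.

In deterministic polynomial time we can partition $Z$ into at most $C_w\Lambda$ parts such that, for every $c\in\mathcal L(e)^{w+1}$, the parts contained in
$$Z(c)=\{z\in Z:c(z)\cdot u(z)=0\}$$
cover all but at most $C_w\big(|Z|/\lambda+(e+g)\Lambda\big)$ points of $Z(c)$.

The partition does not depend on $c$. We obtain it by covering most of the data with a bounded number of curves of small total height.

*Proof.* The points with $u(z)=0$ form one part. Remove them, and assume that $Z$ is still nonempty. Call the points $(z,u(z))\in X\times\mathbb P^w$ the *data points*.

We write $\lesssim$ for an inequality up to a factor $2^{\mathrm{poly}(w)}$. The inductions below have only $w(w+1)$ steps, so they preserve this meaning.

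**Heights.** On $X\times\mathbb P^w$, let $\xi$ be the hyperplane class and $\eta$ the class of a rational fibre. Both are nef, and $\eta^2=0$. For an irreducible $Y\subseteq\mathbb P^w_E$ of dimension $r$, with closure $\overline Y$ in $X\times\mathbb P^w$, we have $\deg Y=\xi^r\eta\cdot\overline Y$. Define
$$\operatorname{ht}Y=\xi^{r+1}\cdot\overline Y\ge0.$$

A form $Q$ of degree $t$ with coefficients in $\mathcal L(h)$ is a section of a line bundle of class $t\xi+h\eta$. Suppose $r\ge1$ and $Q$ does not vanish on $Y$. Its zero set on $\overline Y$ consists of the closures of the components $Y'$ of $Y\cap\{Q=0\}$, together with some number $v$ of *vertical* components, each lying in one fibre. Intersecting its divisor with $\xi^{r-1}\eta$ and with $\xi^r$ gives
$$\sum\deg Y'\le t\deg Y,\qquad v+\sum\operatorname{ht}Y'\le t\operatorname{ht}Y+h\deg Y.\tag{5}$$

**Interpolation.** Put $t=\lambda^{w+1}$ and $J=w(w+1)$, so that $t^w=\lambda^J=\Lambda$. For $1\le j\le J$, put
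$$t_j=(2w)^jt,\qquad h_j=g+\lfloor\lambda^j|Z|/\Lambda\rfloor.$$
Let $I_j$ be the space of forms of degree $t_j$, with coefficients in $\mathcal L(h_j)$, that vanish at all data points. Let $B_j\subseteq\mathbb P^w_E$ be their common zero set, and let $B_0=\mathbb P^w_E$.

Multiplying by monomials shows that $B_j\subseteq B_{j-1}$. Also $B_J=\emptyset$, because some nonzero function in $\mathcal L(g+|Z|)$ vanishes on $Z$.

Take $\mathrm{HF}_{B_j}(t_j)$ monomials of degree $t_j$ that are independent on $B_j$. Their combinations with coefficients in $\mathcal L(h_j)$ form a $K$-space that meets $I_j$ trivially, so its dimension is at most $|Z|$. Therefore
$$\mathrm{HF}_{B_j}(t_j)\le\frac{|Z|}{h_j+1-g}\le\lambda^{-j}\Lambda.\tag{6}$$

**Cutting.** We follow the usual proof of the refined Bézout inequality [Fu, §12.3]. Stage $j$ starts with the list of components of $B_{j-1}$. While the list contains some $Y\not\subseteq B_j$, do the following.

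* If $\dim Y\ge1$, choose $Q\in I_j$ that does not vanish on $Y$. Replace $Y$ by the components of $Y\cap\{Q=0\}$.
* If $\dim Y=0$, remove $Y$ from the list and *output* the curve $\overline Y$.

At the end, the list consists of irreducible subsets of $B_j$ that cover $B_j$. Keep one copy of each component of $B_j$ and discard the rest.

Every $Q$ vanishes at every data point, and every discarded set lies in a kept one. Since $B_J=\emptyset$, each data point ends up on an output curve or on a vertical component. A vertical component contains at most one data point.

**Degrees.** By (5), cutting does not increase the sum of $t_j^{\dim Y}\deg Y$ over the list. So this sum is always $\lesssim\Lambda$, and
$$\sum_{Y\text{ output}}\deg Y\lesssim\Lambda.\tag{7}$$

Let $D_j^r$ be the total degree of the $r$-dimensional components of $B_j$. We claim that
$$t^rD_j^r\lesssim\lambda^{w-r-j}\Lambda.\tag{8}$$
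This holds for $j=0$. For $j\ge1$, there are two kinds of $r$-dimensional components of $B_j$.

* Those that are also components of $B_{j-1}$ contribute $\lesssim\lambda^{-j}\Lambda$ to the left side, by Lemma 4 and (6).
* The others arise by cutting components of $B_{j-1}$ of dimension $r'>r$. By induction they contribute $\lesssim\sum_{r'>r}t^{r'}D_{j-1}^{r'}\lesssim\lambda^{w-r-j}\Lambda$.

This proves (8).

**Total height.** During stage $j$, consider the sum over the list
$$\Psi=\sum_Y\left(t_j^{r+1}\operatorname{ht}Y+r\,h_j\,t_j^r\deg Y\right),\qquad r=\dim Y.$$
By (5), a cut that produces $v$ vertical components lowers $\Psi$ by at least $tv$. Outputting $Y$ lowers it by at least $t\operatorname{ht}Y$.

At the start of stage $j$, the height terms are $\lesssim$ the final value of $\Psi$ in stage $j-1$, and they are zero if $j=1$. The degree terms involve only $r\ge1$. By (8) and the bound $\sum_rt^rD^r_{j-1}\lesssim\Lambda$, they total
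$$\lesssim g\Lambda+\frac{\lambda^j|Z|}{\Lambda}\cdot\lambda^{w-j}\Lambda=g\Lambda+\lambda^w|Z|.$$
So $\Psi\lesssim g\Lambda+\lambda^w|Z|$ throughout. Dividing by $t=\lambda^{w+1}$ gives
$$\#\{\text{vertical components}\}+\sum_{Y\text{ output}}\operatorname{ht}Y\lesssim|Z|/\lambda+g\Lambda.\tag{9}$$

**The partition.** Assign each data point to the first output curve that contains it, and put the remaining points in one further part. By (7), there are $\lesssim\Lambda$ parts.

Let $c\in\mathcal L(e)^{w+1}$. If the linear form $c\cdot u$ vanishes on an output curve $\overline Y$, the corresponding part lies in $Z(c)$. Otherwise the form has at most
$$(\xi+e\eta)\cdot\overline Y=\operatorname{ht}Y+e\deg Y$$
zeros on that curve. The error bound now follows from (7) and (9).

**Running time.** The spaces $I_j$ are found by linear algebra. The number of cuts and all degrees over $E$ are bounded in terms of $w$ and $\lambda$. So the cutting takes a bounded number of calls to routine 2 of Section 2.

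To test whether $(z,u(z))$ lies on an output curve $\overline Y$, take the Chow form of the closed point $Y$. This is the norm to $E$ of $\sum_i\tau_iu_i$, where the $\tau_i$ are indeterminates. Scale it to be regular and nonzero at $z$, and evaluate it at $z$. By Gauss's lemma, the linear factors of the result correspond to the points of $\overline Y$ above $z$. So it suffices to test divisibility by $\tau\cdot u(z)$. $\square$

## 6. The decoder

Put $w=\ell s$, $\lambda=2wC_w$ and $\Lambda=\lambda^{w(w+1)}$.

**Theorem 6.** Suppose $D\ge wsC_w\Lambda$ and $e+g\le n$. Given sets $S_a\subseteq K$ of size at most $\ell$, a deterministic polynomial-time algorithm finds every $f\in\mathcal L(e)$ that has $f(P_a)\in S_a$ for more than $e+3m$ positions $a$.

*Proof.* Call such an $f$ a *solution*. We carry out Steps 1–3 for each block $j$. Write $\sigma=\sigma_j$ and $p=p_j$. Let $K_0\subset K$ and $E_0\subset E$ be the fixed fields of $\sigma$.

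**Step 1: delete the block and interpolate.** This step follows Guruswami and Xing [GX]. Find $A_0,\dots,A_w\in\mathcal L(2m)$, not all zero, such that
$$\sum_{i=0}^wA_i(P_a)\,\sigma^i(y)=0\qquad\text{for all }a\text{ outside block }j\text{ and all }y\in S_a.$$
They exist because there are at least $(w+1)(m+1)>\ell n$ unknowns.

Let $f$ be a solution. Since $\sigma$ fixes the points outside block $j$, the function $\sum_iA_i\sigma^if\in\mathcal L(e+2m)$ has more than $e+2m$ zeros. It is therefore zero. So every solution lies in the $E_0$-space
$$U=\Big\{f\in E:\sum_iA_i\sigma^if=0\Big\}.$$

This space has dimension $w'\le w$. Indeed, a nonzero element $f$ of the kernel gives a right factor $\sigma-\sigma(f)/f$ of the operator. That factor has kernel $E_0f$, so the bound follows by induction on the order. If $w'=0$, only $f=0$ can be a solution, so assume $w'\ge1$.

**Step 2: choose coordinates on $U$.** A basis of $K/K_0$ identifies $E$ with $E_0^p$. The coordinates of any $f\in\mathcal L(e)$ are $K$-linear combinations of its conjugates, so they lie in $\mathcal L(e)\cap E_0$.

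For $a$ in block $j$, let $\mathcal O$ be the ring of functions in $E_0$ that are regular at $P_a$. Let $G_a$ be a basis matrix of $U\cap\mathcal O^p$. This module is a direct summand of $\mathcal O^p$, so $G_a(P_a)$ has rank $w'$.

For a $w'\times p$ matrix $\pi$ over $K_0$, call $a$ *good* if $\pi G_a(P_a)$ is invertible. The determinant is a nonzero polynomial of degree $w'$ in the entries of $\pi$. By the Schwartz–Zippel lemma, a random $\pi$ makes $a$ bad with probability at most $w/q\le1/s$. By exhaustive search we find a $\pi$ with at most $m/s$ bad positions.

Since some position is good, $\pi:U\to E_0^{w'}$ is an isomorphism. Let $b_1,\dots,b_{w'}\in U$ be the preimages of the standard basis. At each good $a$ they are the columns of $G_a(\pi G_a)^{-1}$, so they are regular at $P_a$. Every solution can be written as
$$f=\sum_lc_lb_l,\qquad c_l=(\pi f)_l\in\mathcal L(e)\cap E_0.$$

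**Step 3: repeat the block's data at all conjugate points.** Order each set $S_a$, and fix $i\le\ell$. For each good $a$ in block $j$ such that $S_a$ has an $i$-th element $y_a$, put
$$u(P_a)=(-y_a,b_1(P_a),\dots,b_{w'}(P_a)),\qquad u(\sigma^\nu P_a)=\sigma^\nu u(P_a)\quad(0\le\nu<p).$$
Pad these vectors with zeros to length $w+1$. This defines data on a set $Z$ of at most $pm$ points. Compute the partition of Lemma 5.

For a solution $f$, let $c=(1,c_1,\dots,c_{w'},0,\dots,0)$. Since $\sigma$ fixes $c$,
$$c(\sigma^\nu P_a)\cdot u(\sigma^\nu P_a)=\sigma^\nu\big(f(P_a)-y_a\big).$$
So $Z(c)$ is exactly the union of the orbits of those good $P_a$ with $f(P_a)=y_a$.

A *guess* is a collection of parts. It asserts the equation $f(P_a)=y_a$ for every $a$ whose orbit meets a chosen part. Consider the guess made of all parts contained in $Z(c)$. It asserts only true equations. Each true equation at a good position that it omits accounts for $p$ uncovered points of $Z(c)$. So the number omitted is at most
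$$C_w\left(\frac m\lambda+\frac{(e+g)\Lambda}{p}\right)\le\frac{m}{2w}+\frac mw\le\frac{2m}w.$$

**Step 4: erasure decoding.** Enumerate all ways of making one guess for each of the $w=s\ell$ pairs $(j,i)$. There are at most $2^{wC_w\Lambda}$ ways, which is a constant.

For each solution $f$, one combination asserts only true equations and omits at most $3m$ agreeing positions: at most $m$ bad positions, and at most $2m$ in Step 3. It therefore specifies $f$ at more than $e$ points, which determines $f$.

For every combination, solve the asserted linear system in $\mathcal L(e)$. If it has a unique solution, check that function's agreement and output it if the agreement is large enough. $\square$

## 7. Proof of Theorem 1

Choose, in order,
$$d=\max(L,\lfloor2\ell/\varepsilon\rfloor+1),\qquad s=\lceil4d/\varepsilon\rceil,\qquad D=\max\big(2^{d^2},\,wsC_w\Lambda\big),$$
with $w$ and $\Lambda$ as in Section 6. Then $D$ and $N$ are at most $2^{\mathrm{poly}(L,\ell,1/\varepsilon)}$, and $|K|\le2^{4N^2}$. Lemma 2 gives codes of lengths $n=2sNq_0^i$ for all $i\ge1$, each constructible in polynomial time.

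We have $e\le k-1+m$, $g\le m$ and $\varepsilon n\ge4dm$. Hence
$$e+g<n,\qquad\kappa<k+2dm\le(R+\varepsilon/2)n,\qquad e+3m<(R+\varepsilon)n.$$
So (3) holds, and Section 4 gives (a) and (b). Theorem 6, followed by a check of the agreement, gives (c). $\square$
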